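\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{OpenProblem}[theorem]{Open Problem}
\numberwithin{equation}{section}

\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Bet}{Beta}
\newcommand{\ER}{Erd\H{o}s--R\'enyi }
\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\MC}{\mathcal{MC}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Ps}{\mathsf{P}_*}
\newcommand{\bz}{\bar\zeta}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{\Large The Third Term in the Max-Cut of Sparse Random Graphs}
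\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\MC(c)$ be the limiting size, per node, of a maximum cut in the \ER graph with $n$ nodes and $\lfloor cn\rfloor$ edges. Gamarnik and Li placed $(\MC(c)-c/2)/\sqrt c$ asymptotically between $0.47523$ and $0.55909$. Dembo, Montanari and Sen then proved that $\MC(c)=c/2+\Ps\sqrt{c/2}+o(\sqrt c)$, where $\Ps$ is the ground state energy of the Sherrington--Kirkpatrick model.

We determine the error term in this formula. As $c\to\infty$,
\[
\MC(c)=\frac c2+\Ps\sqrt{\frac c2}-\frac{\kappa+o(1)}{\sqrt{2c}},
\]
where $\kappa\in(0,\infty)$ is given by a two-dimensional Parisi equation. The proof rests on the observation that the effective coupling between two spins is a difference of two conditionally i.i.d.\ variables, and on a sharp estimate for the smoothness of its law at low temperature.

We also prove two results valid for every $c>0$. The inequality $\MC(c)\le c/2+\Ps\sqrt{c/2}$ holds without any error term, and the Ising anti-ferromagnet has the same limiting free energy as the $\pm1$ spin glass at all temperatures.
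\end{abstract}

\section{Introduction and Main Results}

\subsection{Context and previous results}

A maximum cut of a graph is a partition of its nodes into two sets with as many edges as possible between them. For the \ER graph $\mathbb G(n,\lfloor cn\rfloor)$, the size of a maximum cut divided by $n$ converges in probability to a constant $\MC(c)$, by a theorem of Bayati, Gamarnik and Tetali~\cite{BGT}. Coppersmith et al.~\cite{CGHS} showed that $\MC(c)-c/2$ has order $\sqrt c$ for large $c$. By counting locally optimal cuts, Gamarnik and Li~\cite{GL} confined the coefficient of $\sqrt c$ to the interval $[0.47523,0.55909]$. Dembo, Montanari and Sen~\cite{DMS} identified it:
\begin{equation}\label{eq:DMS}
\MC(c)=c/2+\Ps\sqrt{c/2}+o(\sqrt c),
\end{equation}
where $\Ps\approx0.7632$ is the ground state energy of the Sherrington--Kirkpatrick (SK) model. To our knowledge, it was not known whether the error in~\eqref{eq:DMS} is bounded.

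The M\'ezard--Parisi formula for diluted models has recently been proved by OpenAI~\cite{OAI} and by Panchenko~\cite{PanMP,PanPotts}. The last of these papers covers the anti-ferromagnet, and so expresses $\MC(c)$ through an infimum over hierarchical laws of arbitrary depth. It does not by itself give the size of the error in~\eqref{eq:DMS}, and we do not use it.

In physics, expansions in the inverse degree were developed by Goldschmidt and De Dominicis~\cite{GD} and by Parisi and Tria~\cite{PT}; see also~\cite{BP,DNR}. Zero temperature is delicate there. With one step of replica symmetry breaking, the first correction diverges as the temperature vanishes, and the finite-step computations at zero temperature proceed in powers of $c^{-1/2}$. This would put a constant term in~\eqref{eq:DMS}. Boettcher's simulations on regular graphs~\cite{Boe} suggest instead a correction of order $c^{-1/2}$.

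\subsection{Our contribution}

We first define the constant in our main result. Let $\mathcal U$ be the set of nonnegative, nondecreasing, right-continuous, integrable functions on $[0,1)$. For $\gamma\in\mathcal U$ and a $2$-Lipschitz function $\phi$ on $\R$ or $\R^2$, put
\begin{equation}\label{eq:control}
\cS_\gamma(\phi)=\sup_{a}\E\Big[\phi\Big(B_1+\int_0^1\gamma(t)a_t\,dt\Big)-\frac12\int_0^1\gamma(t)|a_t|^2dt\Big].
\end{equation}
Here $B$ is a standard Brownian motion and $a$ is progressively measurable with $|a_t|\le2$. This is the value $\Phi(0,0)$ for the Parisi equation $\partial_t\Phi+\frac12(\sum_i\partial_i^2\Phi+\gamma|\nabla\Phi|^2)=0$ with $\Phi(1,\cdot)=\phi$. It is clear from~\eqref{eq:control} that $\cS_\gamma(\phi)$ is Lipschitz in $\gamma\in L^1$. Auffinger and Chen~\cite{AC} proved that
\[
\Ps=\min_{\gamma\in\mathcal U}\cP(\gamma),\qquad \cP(\gamma)=\cS_\gamma(|\cdot|)-\frac12\int_0^1t\gamma(t)\,dt,
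\]
and Chen, Handschy and Lerman~\cite{CHL} proved that the minimizer $\gamma_*$ is unique. For $x\in\R$ let
\[
\Psi(x)=\cS_{\gamma_*}(\phi_x),\qquad \phi_x(y_1,y_2)=\max_{\tau\in\{\pm1\}^2}(\tau_1y_1+\tau_2y_2+x\tau_1\tau_2).
\]

\begin{theorem}\label{thm:main}
The function $\Psi$ is four times continuously differentiable, and $\kappa=-\Psi^{(4)}(0)/96$ is strictly positive. As $c\to\infty$,
\[
\MC(c)=\frac c2+\Ps\sqrt{\frac c2}-\frac{\kappa}{\sqrt{2c}}+o\Big(\frac1{\sqrt c}\Big).
\]
\end{theorem}

The first two terms are an upper bound at every density.

\begin{theorem}\label{thm:upper}
For every $c>0$ we have $\MC(c)\le c/2+\Ps\sqrt{c/2}$.
\end{theorem}

Both theorems are proved through the $\pm1$ spin glass, in which each edge $e=\{i,j\}$ has an independent uniform sign $J_e$. Let $\cE(c)$ be the limit of $n^{-1}\E\max_{\sigma\in\{\pm1\}^n}\sum_eJ_e\sigma_i\sigma_j$.

\begin{theorem}\label{thm:ZB}
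Let $c,b>0$ and $p\in[0,1]$, and let the signs be independent with $\E J_e=-p$. Then the limit of $n^{-1}\E\log\sum_\sigma\exp(b\sum_eJ_e\sigma_i\sigma_j)$ does not depend on $p$. In particular,
\[
\MC(c)=(c+\cE(c))/2\qquad\text{for every }c>0.
\]
\end{theorem}

Zdeborov\'a and Boettcher~\cite{ZB} conjectured that the ground state energy at zero magnetization on a random regular graph does not depend on the bias of the signs. Theorem~\ref{thm:ZB} is the \ER version of the anti-ferromagnetic half of this conjecture. We prove nothing about the other half, which concerns minimum bisection.

We now describe the proof of Theorem~\ref{thm:main}. As in~\cite{GT,DMS}, we compare models at inverse temperature $b=\beta/\sqrt{2c}$, with $\beta$ fixed and $c$ growing. The derivative of the free energy along this curve is governed by the second derivative, at zero, of the smoothed density of the effective coupling $\Delta=\operatorname{artanh}\la\sigma_1\sigma_2\ra$. To see the ground state with the required precision we take $\beta$ larger than $c^{1/3}$, so we need estimates that are uniform in $\beta$. We observe that $\Delta$ is a difference of two conditionally i.i.d.\ variables. The second derivative is therefore minus the squared $L^2$ norm of a first derivative, and its sign gives Theorem~\ref{thm:upper}. A summation by parts bounds this norm by the probability that four Gibbs samples are pairwise distinct on four given nodes. We show that this probability is $O(\beta^{-3})$, which is exactly the order needed.

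Section~\ref{sec:prelim} collects the tools. Theorems~\ref{thm:ZB} and~\ref{thm:upper} are proved in Sections~\ref{sec:ZB} and~\ref{sec:upper}. Section~\ref{sec:dist} estimates distances between Gibbs samples, and Section~\ref{sec:smooth} deduces the smoothness of the law of $\Delta$. Section~\ref{sec:limit} completes the proof of Theorem~\ref{thm:main}. We end with some open problems.

\section{Preliminary results. Poisson multi-graphs, limit arrays and the Ghirlanda--Guerra identities}\label{sec:prelim}

Let $\mu$ be a finitely supported measure on $\R$. For each atom $x$, place a Poisson number, with mean $n\mu(\{x\})$, of edges of weight $x$, with independent uniform endpoints in $[n]$. Put
\[
f_n(\mu)=\frac1n\E\log\sum_{\sigma\in\{\pm1\}^n}\exp\Big(\sum_{e=\{i,j\}}x_e\sigma_i\sigma_j\Big).
\]
We write $G$ for the Gibbs measure, $\la\cdot\ra$ for its average, and $\sigma^1,\sigma^2,\dots$ for independent samples from it, called replicas. The derivative of $f_n$ in $\mu(\{x\})$ is $\E\log\la e^{x\sigma_i\sigma_j}\ra$, with $i,j$ uniform. We also use the Mecke formula: the expectation of a sum over edges equals the mean number of edges times the expected summand for one added independent edge.

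This multi-graph, with total mass $c$, can be coupled to $\mathbb G(n,\lfloor cn\rfloor)$ so that they differ in $o(n)$ edges on average. We therefore work with it throughout. The spin glass corresponds to $\mu_{c,b}=\frac c2(\delta_b+\delta_{-b})$. Its limiting free energy $f(c,b)$ satisfies
\begin{equation}\label{eq:crude}
b\,\cE(c)\le f(c,b)\le b\,\cE(c)+\log2 .
\end{equation}
The rest of this section concerns the spin glass with $c,b$ fixed. We set $\theta=\tanh b$, and $D$ is the number of edges meeting $\{1,2\}$. Let $r_{ll'}$ be the fraction of nodes where $\sigma^l$ and $\sigma^{l'}$ differ, and let $R_{ll'}=1-2r_{ll'}$ be the overlap.

Add to the Hamiltonian the usual perturbation $n^{1/3}\sum_{p\ge1}2^{-p}u_pg_p(\sigma)$. Here $u\in[1,2]^{\mathbb N}$, and the $g_p$ are independent centered Gaussian processes with covariance $R_{12}^p$. The limiting free energy is unchanged. If $u$ is uniform, then by~\cite[Theorem 3.3]{PanBook}, for every $p$,
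\begin{equation}\label{eq:conc}
n^{-1/3}\,\E\big\la|g_p-\E\la g_p\ra|\big\ra\to0
\end{equation}
in probability with respect to $u$.

For $k$ replicas, call $\bar\sigma_i=(\sigma_i^1,\dots,\sigma_i^k)$ the word at node $i$. For all $i$ and $k$, record this word and the number of edges of each sign that join $i$ to nodes with each given word. These variables are tight. A sequence $(n,u^{(n)})$ with $n\to\infty$ is \emph{regular} if~\eqref{eq:conc} holds along it and the recorded variables converge jointly in law. The limit is a \emph{limit array}.

A limit array is exchangeable in the nodes and in the replicas. In it, frequencies of words, and hence the distances $r_{ll'}$, are defined by averaging over nodes. Gibbs probabilities are defined by averaging over replicas. By exchangeability, both are the limits in law of their finite-$n$ versions, jointly with the array. By de Finetti's theorem, the words at different nodes are i.i.d.\ given the frequencies. Let $\cF_k$ be generated by the variables of the first $k$ replicas, let $\zeta$ be the law of $r_{12}$, and put $\bz(r)=\zeta([r,1])$.

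In the \emph{reduced model} we delete the edges with both ends in $\{1,2\}$ and replace $\sigma_1,\sigma_2$ by $1$ in the perturbation. Such edges exist with probability $O(1/n)$, and the covariance of the perturbation changes by $O(n^{-1/3})$. By Gaussian interpolation, the reduced model has the same limit array.

The next lemma is the Ghirlanda--Guerra identity~\cite{GG}, in the form we need.

\begin{lemma}\label{lem:GG}
Let $\la\cdot\ra'$ be the Gibbs average after adding to the Hamiltonian a function of the signed graph and of $\sigma$ that is bounded by $2bD$. Let $F$ be a function of the signed graph and of $k$ replicas, bounded by a polynomial in $D$. Along a regular sequence, for continuous $\varphi$,
\[
k\,\E\la F\varphi(r_{1,k+1})\ra'=\E\la F\ra'\int\varphi\,d\zeta+\sum_{l=2}^k\E\la F\varphi(r_{1l})\ra'+o(1).
\]
\end{lemma}

\begin{proof}
By truncation we may assume that $F$ vanishes when $D$ exceeds a constant. The new Gibbs measure then has bounded density with respect to $G$. So~\eqref{eq:conc} gives $\E\la Fg_p(\sigma^1)\ra'=\E\la F\ra'\,\E\la g_p\ra+o(n^{1/3})$. Gaussian integration by parts on both sides proves the claim for $\varphi(r)=(1-2r)^p$, and polynomials are dense.
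\end{proof}

In a limit array, the conditional law of $r_{1,k+1}$ given $\cF_k$ is thus $k^{-1}(\zeta+\sum_{l=2}^k\delta_{r_{1l}})$. By Panchenko's theorem~\cite{PanUltra} the distances are ultrametric, and by Talagrand's positivity principle they are at most $1/2$. The identities and ultrametricity determine the law of all the distances from $\zeta$, one replica at a time; see~\cite[Chapter 2]{PanBook}. The same holds conditionally on $\cF_1$, so the distances are independent of $\cF_1$.

All balls below are open. Two balls of radius $\eta>0$ centered at replicas are equal or disjoint. If one of them contains $j\ge1$ of the first $k$ replicas, then
\begin{equation}\label{eq:urn}
\pr(\text{replica $k+1$ falls in this ball}\mid\cF_k)=(j-\bz(\eta))/k .
\end{equation}
Here $\eta$ may be $\cF_k$-measurable. Summing over the balls shows that $t_{k+1}=\min_{l\le k}r_{l,k+1}$ satisfies
\begin{equation}\label{eq:new}
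\pr(t_{k+1}\ge\eta\mid\cF_k)=\frac{\text{number of distinct balls}}k\,\bz(\eta)\le\bz(\eta).
\end{equation}

The following lemma is a case of the independence of cluster weights and spins, due to Panchenko~\cite{PanHE}; see also the appendix of~\cite{PanPotts}.

\begin{lemma}\label{lem:beta}
Let $U$ be a union of $m$ of these balls, containing $j$ of the first $k$ replicas, and suppose $\lambda=j-m\bz(\eta)\in(0,k)$. Let $\alpha=G(E\mid U)$ and $\alpha'=G(E'\mid U^c)$, where $E,E'$ are conditions on $(\sigma_1,\sigma_2)$. Given $\cF_k$, the weight $W=G(U)$ has law $\Bet(\lambda,k-\lambda)$ and is independent of $(\alpha,\alpha')$.
\end{lemma}

\begin{proof}
Represent $\Xi=(\alpha W)^a(\alpha'(1-W))^{a'}$ by $a+a'$ new replicas, and $W^l$ by $l$ further ones. By~\eqref{eq:urn},
\[
\E[\Xi W^l\mid\cF_k]=\E[\Xi\mid\cF_k]\prod_{i=0}^{l-1}\frac{\lambda+a+i}{k+a+a'+i}.
\]
So $W$ has law $\Bet(\lambda+a,k-\lambda+a')$ after tilting by $\Xi$. The case $a=a'=0$ gives $0<W<1$. Dividing by $W^a(1-W)^{a'}$, we see that $W$ has law $\Bet(\lambda,k-\lambda)$ after tilting by any monomial $\alpha^a\alpha'^{a'}$.
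\end{proof}

For a function $v$ of words, let $h_i(v)=\sum_{e=\{i,j\}}J_ev(\bar\sigma_j)$. Put $s=\sigma_1\sigma_2$ and $m=\la s\ra$. Let $F$ be a bounded function of $\bar\sigma_1$ and of the distances among $k$ replicas. In a limit array, the Mecke formula gives
\begin{equation}\label{eq:mecke}
\E[Fh_1(v)]=2c\,\E\Big[F\,v(\bar\sigma_2)\,\E_J\frac{J\prod_{l\le k}(1+\theta Js^l)}{(1+\theta Jm)^k}\Big],
\end{equation}
where $J$ is a uniform sign. This follows by passing to the limit for continuous $F$, and then holds for measurable $F$. Finally, let $L(r)=\log(2e/r)$.

\begin{lemma}\label{lem:union}
Let $z$ be a function of words with values in $\{0,\pm1\}$, and let $r$ be the frequency of nodes with $z(\bar\sigma_i)\ne0$. In a limit array, the average of $z(\bar\sigma_i)h_i(z)$ over $i$ is at most $4\sqrt{cr^3L(r)}+2rL(r)$ in absolute value.
\end{lemma}

\begin{proof}
There are at most $e^{nrL(r)}$ vectors $z\in\{0,\pm1\}^n$ with $rn$ nonzero entries. For each of them and $|\lambda|\le1$, we have $\E\exp(\lambda\sum_eJ_ez_iz_j)\le\exp(cnr^2\lambda^2)$. Take $\lambda=\pm\min(1,\sqrt{L(r)/(cr)})$ and apply a union bound. With high probability, $|\sum_eJ_ez_iz_j|\le n(2\sqrt{cr^3L(r)}+rL(r)+o(1))$ for all $z$. The average in question is the limit of $2/n$ times such a sum.
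\end{proof}

\section{Reduction to the spin glass. Proof of Theorem~\ref{thm:ZB}}\label{sec:ZB}

We use the interpolation of~\cite{FL,GT} on two blocks of $n$ nodes. Two equal blocks are also used by Aronow and Lopatto~\cite{AL} to compare cuts with bisections. The idea that regularity of the free energy rules out symmetry breaking appears, for the Potts spin glass, in the work of Bates and Sohn~\cite{BS}.

For a signed measure $\lambda$ put $\lambda_k=\int(-\tanh x)^kd\lambda$ and $N(\lambda)=\sum_{k\ge1}\max(-\lambda_k,0)$. We have
\[
\log\la e^{x\sigma_i\sigma_j}\ra=\log\cosh x-\sum_{k\ge1}\frac{(-\tanh x)^k}k\la\sigma_i\sigma_j\ra^k .
\]
The average of $\la\sigma_i\sigma_j\ra^k$ over $i,j$ is $\la Q_k^2\ra$, where $Q_k$ is the average of $\sigma_i^1\cdots\sigma_i^k$ over $i$. Hence
\begin{equation}\label{eq:one}
f_n(\mu+\lambda)\le f_n(\mu)+\int\log\cosh x\,d\lambda+N(\lambda).
\end{equation}
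Let $F_n(\mu,\nu)$ be the free energy per node of the model on two blocks, with intensity $n\mu$ inside each block and $2n\nu$ between them. Then $F_n(\mu,0)=f_n(\mu)$ and $F_n(\mu,\mu)=f_{2n}(2\mu)$. If $Q_k'$ and $Q_k''$ are the averages over the two blocks, then
\[
\frac d{dt}F_n(\mu-t\lambda,\nu+t\lambda)=\sum_{k\ge1}\frac{\lambda_k}{2k}\E\la(Q_k'-Q_k'')^2\ra .
\]
Therefore
\begin{equation}\label{eq:two}
F_n(\mu,\nu)\le F_n(\mu-\lambda,\nu+\lambda)+2N(\lambda).
\end{equation}

Let $\mu^p=\frac c2((1+p)\delta_{-b}+(1-p)\delta_b)$. Then $\mu^p_k$ is $c\theta^k$ for even $k$ and $cp\theta^k$ for odd $k$. These numbers are nonnegative, so the same computation with unequal blocks shows that $nf_n(\mu^p)$ is superadditive. Thus $g(p)=\lim_nf_n(\mu^p)$ exists. By~\eqref{eq:one}, $g$ is nonincreasing and Lipschitz on $[0,1]$.

Fix $p\in(0,1)$ and $a=c(1-p)/4$. For small $t$ put
\[
\nu^t=\frac a2(\delta_{b-t}+\delta_{-b-t}),\qquad\mu=\mu^p-\nu^0,\qquad\epsilon=a(1-\theta^2)/c .
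\]
The function $t\mapsto F_n(\mu,\nu^t)$ is convex, because $t$ enters the Hamiltonian linearly. It is also even, as one sees by flipping all spins of one block. So it is minimal at $t=0$. We claim that for small $t>0$, uniformly in $n$,
\begin{equation}\label{eq:chain}
f_n(\mu^p)\le F_n(\mu,\nu^0)\le F_n(\mu,\nu^t)\le f_{2n}(\mu+\nu^t)+O(t^2)\le f_{2n}(\mu^{p+\epsilon t})+O(t^2).
\end{equation}
The first inequality is~\eqref{eq:two} with $\lambda=\nu^0$, and the second was just proved. For the other two, Taylor's formula gives
\[
\nu^t_k=\nu^0_k+\one\{k\text{ odd}\}\,atk\theta^{k-1}(1-\theta^2)+O(t^2k^2\vartheta^k),\qquad\vartheta=\tanh(b+1).
\]
For even $k$ we have $\mu_k\ge\nu_k^0$. For odd $k$, the inequality of arithmetic and geometric means gives $atk\theta^{k-1}\le cp\theta^k+O(t^2k^2\theta^k)$. Hence $N(\mu-\nu^t)=O(t^2)$, and the third inequality is~\eqref{eq:two} with $\lambda=(\mu-\nu^t)/2$. The fourth is~\eqref{eq:one} with $\lambda=\mu+\nu^t-\mu^{p+\epsilon t}$, since both error terms are then $O(t^2)$ by the choice of $\epsilon$.

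Letting $n\to\infty$ in~\eqref{eq:chain} gives $g(p)\le g(p+\epsilon t)+O(t^2)$. So $g'=0$ almost everywhere, and $g$ is constant. The size of the cut defined by $\sigma$ is $\sum_e(1-\sigma_i\sigma_j)/2$. Dividing $g(1)=g(0)$ by $b$ and letting $b\to\infty$ gives $2\MC(c)-c=\cE(c)$. \qed

\section{Upper bound. The effective coupling}\label{sec:upper}

Let $\mu$ be symmetric. In the reduced model, with or without the perturbation, define
\[
p_\pm=G(\sigma_1\sigma_2=\pm1),\qquad\Delta=\tfrac12\log(p_+/p_-),\qquad\chi(\xi)=\E e^{i\xi\Delta},\qquad\psi(x)=\E\log\la e^{x\sigma_1\sigma_2}\ra .
\]
We use the same notation in limit arrays.

Let the $D$ edges meeting $\{1,2\}$ have weights $b_eJ_e$ with $b_e>0$, and other endpoints $j_e$. Condition on $D$, on the $b_e$ and $j_e$, on the rest of the graph, and on the perturbation. What remains random is the sign of each of these edges and whether it is attached to $1$ or to $2$. Put $J_e'=J_e$ in the first case and $J'_e=-J_e$ in the second. Then $J$ and $J'$ are \emph{independent} and uniform on $\{\pm1\}^D$.

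Let $\la\cdot\ra_0$ be the Gibbs average without these edges. Put $s_e=\sigma_1\sigma_{j_e}$ and
\[
A=A(J)=\tfrac12\log\Big\la\exp\sum_eb_eJ_es_e\Big\ra_0,\qquad A'=A(J').
\]
Under $\la\cdot\ra_0$, the spins $\sigma_1,\sigma_2$ are uniform and independent of each other and of the rest. The $D$ edges contribute $\sum b_eJ_es_e$ if $\sigma_1\sigma_2=1$, and $\sum b_eJ'_es_e$ otherwise. Therefore
\begin{equation}\label{eq:iid}
\Delta=A-A',\qquad\chi(\xi)=\E\,|\E_Je^{i\xi A}|^2\ge0 .
\end{equation}
The function $\psi$ is even, $\psi(0)=0$, and $\psi''(x)=\E\sech^2(\Delta+x)$. The Fourier transform of $\sech^2$ is $w(\xi)=\pi\xi/\sinh(\pi\xi/2)\in(0,2]$. Hence
\begin{equation}\label{eq:fourier}
\psi(x)=\frac1{2\pi}\int w(\xi)\chi(\xi)\,\frac{1-\cos\xi x}{\xi^2}\,d\xi .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Along the segment from $\mu_{c,b}$ to $\mu_{4c,b/2}$, the derivative of $f_n$ is $c(4\psi(b/2)-\psi(b))+O(1/n)$. Since $1-\cos2x\le4(1-\cos x)$, formulas~\eqref{eq:iid} and~\eqref{eq:fourier} give $\psi(b)\le4\psi(b/2)$. So $f(c,b)\le f(4c,b/2)$, and~\eqref{eq:crude} yields $\cE(c)\le\cE(4c)/2$. Thus $\cE(c)/\sqrt{2c}$ does not decrease when $c$ is multiplied by $4$. By Theorem~\ref{thm:ZB} and~\eqref{eq:DMS} it tends to $\Ps$. Hence $\cE(c)\le\Ps\sqrt{2c}$, which is the claim.
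\end{proof}

\section{Lower bound. Distances between replicas}\label{sec:dist}

From now on $\beta=b\sqrt{2c}$. We call $(c,b)$ \emph{admissible} if $b\le\beta^{-1/4}$ and $\beta$ exceeds a large absolute constant. All estimates below are uniform over admissible pairs and over their limit arrays. The symbol $\lesssim$ hides an absolute constant, and $o_\beta(1)$ tends to zero as $\beta\to\infty$. Note that $c\theta$ has order $\beta\sqrt c$.

The main result of this section is the following.

\begin{proposition}\label{prop:four}
For $0<\eta\le1$, the probability that four replicas have pairwise distinct restrictions to the nodes $\{1,2,3,4\}$, and that $\min_{l<l'\le4}r_{ll'}\le\eta$, is $\lesssim\eta^{1/30}\beta^{-3}$.
\end{proposition}

\subsection{Two replicas}

The next lemma agrees, up to logarithms, with the low-temperature behavior predicted for the SK model in~\cite{TAP}.

\begin{lemma}\label{lem:two}
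For $0<r\le1$ we have $\bz(r)\lesssim\beta^{-1}\sqrt{L(r)/r}$. Moreover,
\begin{equation}\label{eq:entropy}
0\le f(c,b)-b\,\cE(c)\lesssim\beta^{-2}\log^2\beta .
\end{equation}
\end{lemma}

\begin{proof}
Apply~\eqref{eq:mecke} with $k=2$, with $v=z$ where $z(a)=(a^1-a^2)/2$, and with $F=\varphi(r_{12})z(\bar\sigma_1)$, where $\varphi\ge0$. If both nodes $1$ and $2$ separate the two replicas, then $s^1=s^2=z(\bar\sigma_1)z(\bar\sigma_2)$. Also,
\[
\E_J\frac{J(1+\theta J)^2}{(1+\theta Jx)^2}\ge\frac\theta2(1-x)\qquad(|x|\le1).
\]
Taking $x=s^1m$ and representing $m$ by a third replica, we get
\[
\E[\varphi\,z(\bar\sigma_1)h_1(z)]\ge c\theta\,\E\big[\varphi\,|z(\bar\sigma_1)z(\bar\sigma_2)|\,(1-s^1s^3)\big].
\]
Given $r_{12}=r>0$, the event $t_3\ge r$ has probability $\bz(r)$, by~\eqref{eq:new}. On this event $r_{13}=r_{23}$, so $\sigma^3$ agrees with $\sigma^1$ on exactly half of the nodes where $\sigma^1\ne\sigma^2$. The right side is thus at least $c\theta\,\E[\varphi\,r_{12}^2\bz(r_{12})]$. Lemma~\ref{lem:union} now gives, for $\zeta$-almost every $r>0$,
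\[
\beta\bz(r)\lesssim\sqrt{L(r)/r}+L(r)/(r\sqrt c).
\]
If $L(r)/r\le c$, the first term dominates. Otherwise the claimed bound is trivial, since $\sqrt c\ge\beta$. The bound is decreasing in $r$, so it extends from $\zeta$-almost every $r$ to every $r$.

Take $r_0=C\beta^{-2}\log\beta$, with $C$ so large that $\bz(r_0)\le1/2$. Along a regular sequence, with probability bounded away from zero, some Hamming ball of radius $r_0n$ has Gibbs mass at least $1/4$. The partition function is then at most $4e^{nr_0L(r_0)}$ times its largest term. The maximum of the perturbation is $o(n)$, and both the free energy and the ground state energy concentrate. Hence $f(c,b)\le b\,\cE(c)+r_0L(r_0)$.
\end{proof}

By~\eqref{eq:new} and Lemma~\ref{lem:two}, for each fixed $a>1/2$ and $k$,
\begin{equation}\label{eq:moments}
\E[t_{k+1}^a\mid\cF_k]\le C_a\beta^{-1},\qquad\E(t_2\cdots t_{k+1})^a\le C_a^k\beta^{-k}.
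\end{equation}

\subsection{Local fields}

Let $y(\sigma)$ be the sum of $J_e\sigma_i\sigma_j$ over the edges meeting $\{1,2\}$. Let $y_1(\sigma)$ be the same sum over the edges at node $1$.

\begin{lemma}\label{lem:field}
In a limit array, $\E\la y^4\ra+\E\la y_1^4\ra\lesssim c^2$.
\end{lemma}

\begin{proof}
We treat $y$; the proof for $y_1$ is the same with node $1$ alone. Let $S=\sum_eJ_e\sigma_{j_e}$, and let $\la\cdot\ra'$ be $\la\cdot\ra_0$ tilted by $e^{bS}$. In the reduced model, condition $G$ on one of the four values of $(\sigma_1,\sigma_2)$. By the symmetry of the signs, the conditional average of $y^4$ has the law of $\la S^4\ra'$. So it suffices to bound $\limsup_n\E\la S^4\ra'$. Restoring the full perturbation changes this by $o(1)$, and then Lemma~\ref{lem:GG} applies to $\la\cdot\ra'$.

Expand one factor of $S$ and use the Mecke formula. With $j$ uniform, $J$ a new sign and $\tau=J\sigma_j$,
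\[
\E\la S^4\ra'=(4c+o(1))\,\E\Big\la\tau(S+\tau)^3\,\frac{1+\theta\tau}{1+\theta\tau\sigma_j\la\sigma_j\ra'}\Big\ra' .
\]
The fraction is $1+O(\theta(1-\sigma_j\la\sigma_j\ra'))$. Also $\tau(S+\tau)^3=\tau S^3+O(S^2+1)$, and $\E_J\tau=0$. Therefore
\[
\E\la S^4\ra'\lesssim c\,\E\la S^2+1\ra'+c\theta\,\E\la|S(\sigma^1)|^3r_{12}\ra'+o(1).
\]
By Lemma~\ref{lem:GG} with $k=1$ and by~\eqref{eq:moments}, the second term is $\lesssim\sqrt c\,\E\la|S|^3\ra'+o(1)$. H\"older's inequality completes the proof.
\end{proof}

\subsection{Four replicas}

\begin{proof}[Proof of Proposition~\ref{prop:four}]
Let $\rho_1\ge\rho_2\ge\rho_3$ be $t_2,t_3,t_4$ in decreasing order. They do not depend on the labeling of the replicas, because the number of $t_l\ge r$ is one less than the number of distinct balls of radius $r$. The largest distance is $\rho_1$ and the smallest is $\rho_3$. With $\Pi=\rho_1\rho_2\rho_3$, the bound~\eqref{eq:moments} gives
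\begin{equation}\label{eq:Pi}
\E[\Pi^{6/11};\rho_3\le\eta]\le\eta^{1/30}\,\E\,\Pi^{6/11-1/30}\lesssim\eta^{1/30}\beta^{-3}.
\end{equation}

Condition on the frequencies of words, and label the replicas so that $r_{12}=\rho_3$. By ultrametricity there are two cases.

In the first case, some triple containing replicas $1$ and $2$ has diameter $\rho_2$. A node that separates $1$ from $2$ leaves some pair of this triple unseparated, and another node must separate that pair. So the conditional probability of four distinct restrictions is $\lesssim\rho_2\rho_3\le\Pi^{2/3}$.

In the second case, $r_{34}=\rho_2<r_{13}=\rho_1$. Let $\varpi\le\rho_3$ be the frequency of nodes that separate both $1$ from $2$ and $3$ from $4$. Either two different nodes separate these two pairs, or one node separates both and another node separates some further pair. So the conditional probability is $\lesssim\rho_2\rho_3+\rho_1\varpi$. If $\rho_3>\rho_1^5$, then $\rho_1\varpi\le\Pi^{1/2}\rho_1^{1/2}\le\Pi^{6/11}$.

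By~\eqref{eq:Pi}, it remains to bound the contribution of $\rho_1\varpi$ when $\rho_3\le\rho_1^5$. For three replicas put
\[
\rho=r_{13},\qquad\varphi=\one\{0<r_{12}\le\min(\eta,\rho^5)\},\qquad F=\varphi\,\one\{\sigma_1^1\ne\sigma_1^2\}.
\]
Let $U$ be the ball of radius $\rho$ around $\sigma^3$, and put
\[
W=G(U),\qquad V=G(U\cap\{\sigma_1\ne\sigma_1^3\}).
\]
Let $m_0$ be the Gibbs mean of $\sigma_1$ given $U^c$. Up to the number of labelings, the remaining contribution is at most $\E[F\rho V]$. We shall prove that
\begin{equation}\label{eq:ward}
\beta\,\E[F\rho V]\lesssim\E[\varphi\,r_{12}^{3/4}].
\end{equation}
This suffices, by~\eqref{eq:moments}, because $\varphi\,r_{12}^{3/4}\le\eta^{1/30}(t_2t_3)^{43/72}$.

On $\{\varphi=1\}$, the nodes with $\sigma^1_j=\sigma^2_j=\sigma^3_j$ have frequency $\pi_+=1-\rho-r_{12}/2\ge1/4$. Those with $\sigma^1_j=\sigma^2_j\ne\sigma^3_j$ have frequency $\pi_-=\rho-r_{12}/2\ge\rho/2$. For a word $a=(a^1,a^2,a^3)$ let
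\[
v(a)=a^3\,\one\{a^1=a^2\}\big(\pi_-\one\{a^3=a^1\}+\pi_+\one\{a^3\ne a^1\}\big).
\]
We estimate $\Xi=\E[F\sigma_1^3h_1(v)]$ from both sides.

\emph{Upper estimate.} The function $v$ is a linear combination of $a^1,a^2,a^3$ and $z(a)=a^3\one\{a^1\ne a^2\}$. The coefficients are bounded functions of the distances. The variable $|h_1(a^l)|=|y_1(\sigma^l)|$ is independent of the distances. So H\"older's inequality, given the distances, and Lemma~\ref{lem:field} show that $\E[F|h_1(a^l)|]\lesssim\sqrt c\,\E[\varphi r_{12}^{3/4}]$. Since $F\sigma_1^3=\varphi z(\bar\sigma_1)$, Lemma~\ref{lem:union} gives the same bound for the term with $z$. Thus
\begin{equation}\label{eq:Xiupper}
\Xi\lesssim\sqrt c\,\E[\varphi\,r_{12}^{3/4}].
\end{equation}

\emph{Lower estimate.} Apply~\eqref{eq:mecke}, which by linearity allows coefficients that depend on the distances. Where $Fv(\bar\sigma_2)\ne0$ we have $s^1=-s^2$. Hence
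\[
\Xi=2c(1-\theta^2)\,\E\Big[F\,|v(\bar\sigma_2)|\,\E_J\frac{J(1+\theta J)}{(1+\theta Js^3m)^3}\Big].
\]
In $m=\la\sigma_1\sigma_2\ra$, replace $\sigma_2$ by $\sigma_2^3$ on $U$ and by $\sigma_2^1$ on $U^c$. This gives a variable $\tilde m$ with
\[
s^3\tilde m=W-2V+\sigma_1^3\sigma_2^3\sigma_2^1\,(1-W)m_0 .
\]
If a fourth replica lies in $U$, then $t_4=r_{34}$. Otherwise $t_4=\min(r_{14},r_{24})$. In both cases, the nodes with $\sigma^1_j=\sigma^2_j$ at which the replacement is wrong have frequency at most $t_4$. So~\eqref{eq:moments} gives
\[
\E\big[F\,|v(\bar\sigma_2)|\,|m-\tilde m|\big]\le2\,\E[Ft_4]\lesssim\beta^{-1}\E[\varphi r_{12}].
\]
The average over $J$ is $O(\theta)$-Lipschitz in $m$. Replacing $m$ by $\tilde m$ therefore changes $\Xi$ by $O(\sqrt c\,\E[\varphi r_{12}])$.

Now average over node $2$. Under the weight $|v|$, each value of $\sigma_2^3\sigma_2^1$ has mass $\pi_+\pi_-$. With $J,J'$ independent uniform signs, we obtain
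\[
\Xi=4c(1-\theta^2)\,\E[F\pi_+\pi_-H(V)]+O(\sqrt c\,\E[\varphi r_{12}]),
\]
where
\[
H(V)=\E_{J,J'}\frac{J(1+\theta J)}{(1+\theta J(W-2V)+\theta J'(1-W)m_0)^3}.
\]
Since $\theta$ is small, differentiation gives $H(V)\ge H(0)+\theta V$.

On $\{r_{12}<\rho\}$ we have $\bz(\rho)<1$ almost surely. By Lemma~\ref{lem:beta}, given $\cF_3$ and $m_0$, the weight $W$ has law $\Bet(1-\bz(\rho),2+\bz(\rho))$. If $W$ has law $\Bet(\lambda,\lambda')$, then $\E(xW+x'(1-W))^{-\lambda-\lambda'}=x^{-\lambda}x'^{-\lambda'}$ for $x,x'>0$. Consequently
\[
\E[H(0)\mid\cF_3,m_0]=\E_J\big[J(1+\theta J)^{\bz(\rho)}\big]\;\E_{J'}(1+\theta J'm_0)^{-2-\bz(\rho)}\ge0 .
\]
It follows that $c\theta\,\E[F\rho V]\lesssim\max(\Xi,0)+\sqrt c\,\E[\varphi r_{12}]$. Together with~\eqref{eq:Xiupper}, this proves~\eqref{eq:ward}.
\end{proof}

\section{Smoothness of the law of the effective coupling}\label{sec:smooth}

\begin{proposition}\label{prop:smooth}
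In a limit array, the measure $M(d\xi)=\beta^3\xi^2w(\xi)\chi(\xi)\,d\xi$ satisfies
\[
M(\R)\lesssim1,\qquad\lim_{\delta\to0}\ \limsup_{\beta\to\infty}\ M\big(\{|\xi|>1/(\delta\beta)\}\big)=0 .
\]
\end{proposition}

The first assertion gives the order of the correction in Theorem~\ref{thm:main}. The second is needed to identify its coefficient.

\subsection{Summation by parts}

In this subsection $n$ is finite, and we use the reduced model and the conditioning of Section~\ref{sec:upper}. Let $\la\cdot\ra_J$ be $\la\cdot\ra_0$ tilted by $\exp(b\sum_eJ_es_e)$. Then $\la\cdot\ra_J$ and $\la\cdot\ra_{J'}$ give the law of $(s_e)$ under $G$ conditioned on $\sigma_1\sigma_2=1$ and on $\sigma_1\sigma_2=-1$. On these two events, $y$ equals $\sum J_es_e$ and $\sum J'_es_e$ respectively. Define the following functions of $J$, with $y=\sum J_es_e$:
\[
Y=\la y\ra_J,\qquad T=\sum_e(1-\la s_e\ra_J^2),\qquad X_\pm=\frac{\la\max(\pm y,0)\ra_J}{\sqrt c},\qquad X_0=\frac{bT}{\sqrt c}.
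\]
A prime denotes the value at $J'$.

We use the kernels $q(x)=\sech5x$ and $K(x)=\sech4x$. Each derivative of $q$ is $O(q)$. Since $\hat q(\xi)=\frac\pi5\sech\frac{\pi\xi}{10}$ and $\hat K(\xi)=\frac\pi4\sech\frac{\pi\xi}8$, we have
\begin{equation}\label{eq:kernels}
w\lesssim\hat q^2,\qquad(1+\xi^2)\hat q^2\lesssim\hat K,\qquad q*q\lesssim K,\qquad K(\Delta)\lesssim(p_+p_-)^2 .
\end{equation}
For $X\in\{X_+,X_-,X_0\}$ put
\[
C_X(x)=\beta\,\E[K(\Delta-x)XX'],\qquad\Lambda_X(d\xi)=\frac\beta{2\pi}\hat K(\xi)\,\E|\E_JXe^{i\xi A}|^2d\xi .
\]
Then $C_X$ is the Fourier transform of the positive measure $\Lambda_X$.

\begin{lemma}\label{lem:parts}
If $D\ge1$, then $\sup_t\E_J\sech^2(A-t)\lesssim\E_J|Y|/(Db)$. For large $n$ and every Borel set $I$,
\[
M(I)\lesssim\sum_X\Lambda_X(I)+b^2C_{X_0}(0)+\beta^3e^{-1/b}.
\]
\end{lemma}

\begin{proof}
Let $q_\pm(x)=q(x+b/2)\pm q(x-b/2)$. For a single uniform sign $J$ and $|m|\le1$, put
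\[
\Gamma(m)=\E_J\big[Jm\,q_+(x+\ell)-q_-(x+\ell)\big],\qquad\ell=\tfrac12\log(1+\theta Jm).
\]
At $m=\pm1$ we have $x+\ell=x'+Jmb/2$, with $x'$ not depending on $J$. Both terms then average to $(q(x'+b)-q(x'-b))/2$, so $\Gamma(\pm1)=0$. Differentiating and expanding in $b$ gives $\Gamma'(m)=2bm\,q'(x)+O(b^2q(x))$. Hence
\begin{equation}\label{eq:Gamma}
\Gamma(m)=(1-m^2)\big(-b\,q'(x)+O(b^2q(x))\big).
\end{equation}

Let $m_e$ be the value of $\la s_e\ra_J$ when $J_e$ is set to zero. Then $A-\frac12\log(1+\theta J_em_e)$ does not depend on $J_e$, and $\la s_e\ra_J=(m_e+\theta J_e)/(1+\theta J_em_e)$. It follows that
\begin{equation}\label{eq:reaction}
1-m_e^2=(1+O(b))(1-\la s_e\ra_J^2),\qquad\sum_eJ_em_e=Y-(1+O(b))\,bT .
\end{equation}
Apply~\eqref{eq:Gamma} to each $J_e$ and sum over $e$. For every $t$ this gives
\begin{equation}\label{eq:parts}
D\,\E_Jq_-(A-t)=\E_J[q_+(A-t)Y]-b\,\E_J[(2q-q')(A-t)\,T]+O\big(b^2\E_J[q(A-t)T]\big).
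\end{equation}

Since $\E_J[J_em_e]=0$, the second identity in~\eqref{eq:reaction} gives $b\,\E_JT\lesssim\E_J|Y|$. Sum~\eqref{eq:parts} over $t\in t_0+b/2+b\mathbb Z_{\ge0}$. The left side telescopes, and we get $\E_Jq(A-t_0)\lesssim\E_J|Y|/(Db)$. As $\sech^2\lesssim q*\sech^2$, the first claim follows.

For the second claim, take Fourier transforms in $t$ in~\eqref{eq:parts}. The left side has modulus $2D|\sin(b\xi/2)|\,\hat q(\xi)\,|\E_Je^{i\xi A}|$. If $D\ge c$ and $|\xi|\le1/b$, this is at least a constant times $\sqrt c\,\beta|\xi|\hat q(\xi)|\E_Je^{i\xi A}|$. By~\eqref{eq:kernels}, the transforms of the two main terms have squared modulus $\lesssim c\hat K(\xi)\sum_X|\E_JXe^{i\xi A}|^2$. The error term has squared $L^2$ norm $\lesssim b^2c\,\E_{J,J'}[K(\Delta)X_0X_0']$. Now square, multiply by $\beta/c$, integrate over $I$, and take expectations. The event $D<c$ has probability at most $e^{-c}$. This event and the frequencies $|\xi|>1/b$ contribute $\lesssim\beta^3e^{-1/b}$.
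\end{proof}

\subsection{Bounds on $C_X$}

The functions $C_X$ converge along a regular sequence, since $X\lesssim D$.

\begin{lemma}\label{lem:C}
In a limit array, for each $X\in\{X_+,X_-,X_0\}$,
\[
C_X(0)\lesssim1,\qquad\lim_{\delta\to0}\ \limsup_{\beta\to\infty}\ \sup_{|x|\le\delta\beta/8}\big(C_X(0)-C_X(x)\big)=0 .
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:smooth}]
We have $\Lambda_X(\R)=C_X(0)$. The usual tail bound for characteristic functions gives $\Lambda_X(\{|\xi|>2/x_0\})\le2\sup_{|x|\le x_0}(C_X(0)-C_X(x))$. Insert these in Lemma~\ref{lem:parts}, let $n\to\infty$, and apply Lemma~\ref{lem:C}. Admissibility makes the last two terms in Lemma~\ref{lem:parts} $o_\beta(1)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:C}]
We write $C_X$ in terms of $2k$ replicas. For $X_\pm$, take $k=1$ and $F=c^{-1}\prod_{l\le2}\max(\pm y(\sigma^l),0)$. For $X_0$, take $k=2$ and $F=4b^2c^{-1}N_{12}N_{34}$, where $N_{ll'}$ counts the edges with $s_e^l\ne s_e^{l'}$. Let $\cT$ be the event that $s=\sigma_1\sigma_2$ equals $1$ in the first $k$ replicas and $-1$ in the next $k$. Then $F\ge0$ and
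\begin{equation}\label{eq:CX}
C_X(x)=\beta\,\E\big[F\one_\cT\,K(\Delta-x)(p_+p_-)^{-k}\big].
\end{equation}
At $x=0$ the factor $K(\Delta)(p_+p_-)^{-k}$ is bounded, by~\eqref{eq:kernels}. Let $\Omega_\eta$ be the event that all distances among the $2k$ replicas are at least $\eta$.

\emph{Step 1: boundedness.} Let $k=2$. By the Mecke formula we may replace the one or two edges counted in $N_{12}N_{34}$ by added edges to new nodes. This changes the law of four replicas by a bounded factor. The event counted requires that $\sigma_1\sigma_2$ separates $\{1,2\}$ from $\{3,4\}$, that $\sigma_1\sigma_j$ separates $1$ from $2$, and that $\sigma_1\sigma_{j'}$ separates $3$ from $4$. So the four replicas are pairwise distinct on $\{1,2,j,j'\}$. Since $2b^2c=\beta^2$, Proposition~\ref{prop:four} gives
\begin{equation}\label{eq:k2}
\beta\,\E[F\one_\cT]\lesssim1,\qquad\beta\,\E[F\one_{\cT\setminus\Omega_\eta}]\lesssim\eta^{1/30}.
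\end{equation}

Let $k=1$. Then $\E[F^{3/2}\one_\cT]\lesssim c^{-3/2}\,\E[\sech^2(A-A')\la|y|^3\ra_J]$. At finite $n$, average first over $J'$ using Lemma~\ref{lem:parts}, and then use Lemma~\ref{lem:field}. The last expectation is $\lesssim\E\la y^4\ra_J/(cb)+c^3e^{-c}\lesssim c/b$; here the proof of Lemma~\ref{lem:field} bounds the conditional average $\la y^4\ra_J$ as well. Also, given $r_{12}$, the event $\cT$ has probability at most $2r_{12}$. By~\eqref{eq:moments},
\begin{equation}\label{eq:k1}
\beta\,\E[F^{3/2}\one_\cT]\lesssim1,\qquad\beta\,\pr(\cT)\lesssim1,\qquad\beta\,\pr(\cT\setminus\Omega_\eta)\lesssim\eta^{1/3}.
\end{equation}
By H\"older's inequality, \eqref{eq:k2} holds for $k=1$ too. In particular $C_X(0)\lesssim1$.

\emph{Step 2: $s$ is almost constant on each ball.} Fix $\eta$ and $\delta$. Constants $C_\eta$ may depend on $\eta$, and $o_\beta(1)$ may depend on both. By Lemma~\ref{lem:two} and~\eqref{eq:new}, $\bz=\bz(\eta)\le C_\eta/\beta$ and $\pr(\Omega_\eta)\le C_\eta\beta^{1-2k}$. We may assume $\pr(\Omega_\eta)>0$. On $\Omega_\eta$, let $B_l$ be the ball of radius $\eta$ around $\sigma^l$, and put
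\[
U=B_1\cup\dots\cup B_k,\qquad W=G(U),\qquad\alpha=G(s=-1\mid U),\qquad\alpha'=G(s=1\mid U^c).
\]
Let $\mathcal B$ be the event that $\cT$ and $\Omega_\eta$ hold and $\max(\alpha,\alpha')>e^{-\delta\beta}$. We claim that
\begin{equation}\label{eq:bad}
\pr(\mathcal B\mid\Omega_\eta)\le C_\eta\delta+o_\beta(1).
\end{equation}
Let $V_l=G(B_l\cap\{s\ne s^l\})$, and let $V_0$ be the mass outside all $2k$ balls. On $\cT$, both $\alpha$ and $\alpha'$ are at most $\sum_{l=0}^{2k}V_l/\min(W,1-W)$. By Lemma~\ref{lem:beta}, $W$ has conditional law $\Bet(k-k\bz,k+k\bz)$. So $\min(W,1-W)\ge5e^{-\delta\beta}$ with conditional probability $1-o_\beta(1)$. It remains to bound $\pr(V_l>e^{-2\delta\beta}\mid\Omega_\eta)$ for each $l$.

The conditional law of $V_0$ is $\Bet(2k\bz,2k-2k\bz)$, whose density at $x$ is $O(\bz/x)$. This gives the bound $C_\eta\delta$ for $l=0$.

For $l\ge1$ it suffices to treat $l=1$. Represent $V_1^a$ by $a$ replicas, and sample them before replicas $2,\dots,2k$. By~\eqref{eq:new},
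\[
\E[V_1^a\mid\Omega_\eta]=\E[V_1^a]\prod_{i=1}^{2k-1}\frac i{a+i}.
\]
So conditioning on $\Omega_\eta$ multiplies $V_1$, in law, by an independent $\Bet(1,2k-1)$ variable. It can only make $V_1$ smaller. If $V_1>e^{-2\delta\beta}$, then either $s^1$ is the less likely value of $s$, or $|\Delta|\le\delta\beta$. The first event has probability at most $\E\sech^2\Delta\le4\,\E r_{12}\lesssim1/\beta$. For the second, $\chi\ge0$ gives $\E\sech^2(\Delta+x)\le\E\sech^2\Delta$ for all $x$. Hence $\pr(|\Delta|\le\delta\beta)\lesssim\delta+1/\beta$. This proves~\eqref{eq:bad}.

For $k=2$ we have $F\lesssim\beta^2(D/c)^2$, and $\E[(D/c)^2;D>10c]\lesssim e^{-c}$. For $k=1$ we use~\eqref{eq:k1} and H\"older's inequality. In both cases~\eqref{eq:bad} gives, for $\delta\le1$,
\begin{equation}\label{eq:badF}
\beta\,\E[F\one_{\mathcal B}]\le C_\eta\delta^{1/3}+o_\beta(1).
\end{equation}

\emph{Step 3: integrating over $W$.} On $(\cT\cap\Omega_\eta)\setminus\mathcal B$, condition on $\cF_{2k}$, $\alpha$ and $\alpha'$. This fixes $F$. By Lemma~\ref{lem:beta}, the variable $\omega=\frac12\log(W/(1-W))$ has density
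\[
c_0\,(W(1-W))^k\,e^{-2k\bz\omega},\qquad c_0\lesssim1 .
\]
We have $p_+=W(1-\alpha)+(1-W)\alpha'$. If $|\omega|\le\delta\beta/4$, then $p_+/W$ and $p_-/(1-W)$ are $1+o_\beta(1)$. On this range $\Delta=\omega+o_\beta(1)$ and $|2k\bz\omega|\le C_\eta\delta$. The complementary range has probability $o_\beta(1)$.

Let $I(x)$ be the conditional expectation of $K(\Delta-x)(p_+p_-)^{-k}$. The integrand is nonnegative, and it is bounded when $x=0$. So for $|x|\le\delta\beta/8$,
\[
I(x)\ge c_0e^{-C_\eta\delta}\int K-o_\beta(1),\qquad I(0)\le c_0e^{C_\eta\delta}\int K+o_\beta(1).
\]
Combining this with~\eqref{eq:CX}, \eqref{eq:k2} and~\eqref{eq:badF} gives
\[
C_X(0)-C_X(x)\le C\eta^{1/30}+C_\eta\delta^{1/3}+o_\beta(1).
\]
Let $\beta\to\infty$, then $\delta\to0$, and then $\eta\to0$.
\end{proof}

\section{Computing the limit. Proof of Theorem~\ref{thm:main}}\label{sec:limit}

To a limit array associate $\gamma(t)=\beta\,\pr(R_{12}\le t)$, for $0\le t<1$. By Lemma~\ref{lem:two}, $\gamma(t)\lesssim(1-t)^{-2/3}$. So all these functions lie in a fixed $L^1$-compact subset of $\mathcal U$.

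Let $Z_n(u)$ be the perturbed partition function. Following Aizenman, Sims and Starr~\cite{ASS}, consider the increment
\[
\mathsf V_n(u)=\beta^{-1}\big(\E\log Z_n(u)-\E\log Z_{n-1}(u)\big).
\]

We use the standard evaluation of Gaussian cavity terms. Suppose that the distances sampled from a sequence of random measures on $\{\pm1\}^n$ converge in law to those of the limit array. Let $z_1,z_2,z_3$ be independent centered Gaussian processes, independent of the measures, with covariances $R_{12}$, $R_{12}$ and $R_{12}^2/2$. Then for $2$-Lipschitz $\phi$ and $v>0$,
\begin{equation}\label{eq:RPC}
\frac1\beta\E\log\la e^{\beta\phi(z_1,z_2)}\ra\to\cS_\gamma(\phi),\qquad\frac1\beta\E\log\la e^{\beta\sqrt v\,z_3}\ra\to\frac v2\int_0^1t\gamma(t)\,dt .
\end{equation}
Indeed, the left sides are continuous functionals of the law of the overlap array. That law is a limit of laws of Ruelle cascades, and on a cascade the left sides are given by the Parisi recursion; see~\cite[Chapters 1--3]{PanBook}. The recursion equals~\eqref{eq:control} by the Bou\'e--Dupuis formula~\cite{BD}, applied on each interval where $\gamma$ is constant.

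\begin{lemma}\label{lem:cavity}
In a limit array, for every $x$,
\[
\beta^{-1}\psi(\beta x)=\cS_\gamma(\phi_x)-\cS_\gamma(\phi_0)+o_\beta(1).
\]
Every limit point of $\mathsf V_n$ along the corresponding regular sequence equals $\cP(\gamma)+o_\beta(1)$.
\end{lemma}

\begin{proof}
Let $S_1$ and $S_2$ be the sums of $J_e\sigma_{j_e}$ over the edges at nodes $1$ and $2$. In the reduced model, $\psi(\beta x)$ is the difference between the values at $x$ and at $0$ of
\[
\E\log\Big\la\sum_{\tau\in\{\pm1\}^2}\exp(b\tau_1S_1+b\tau_2S_2+\beta x\tau_1\tau_2)\Big\ra_0 .
\]
Similarly, let $\la\cdot\ra_1$ be the Gibbs average with node $1$ removed. The model on $n-1$ nodes is obtained from it by adding a Poisson number of edges with mean $c+o(1)$. The covariances of the perturbations differ by $o(1)$. Hence
\[
\beta\mathsf V_n=\E\log\la2\cosh bS_1\ra_1-\E\log\Big\la\exp\Big(b\sum_{\text{added }e}J_e\sigma_i\sigma_j\Big)\Big\ra_1+o(1).
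\]
By Lemma~\ref{lem:GG}, the distances under $\la\cdot\ra_0$ and $\la\cdot\ra_1$ satisfy, in the limit, the Ghirlanda--Guerra identities with the same $\zeta$. So~\eqref{eq:RPC} applies to both.

For any probability measure and any $\pm1$-valued function $s$,
\[
\E_J\log\la e^{bJs}\ra=\tfrac12\log\big(1+(1-\la s\ra^2)\sinh^2b\big)=\tfrac12b^2(1+O(b^2))(1-\la s\ra^2).
\]
For a Gaussian coefficient of $s$, the derivative of the expected logarithm with respect to the variance is $\frac12\E(1-\la s\ra^2)$. Interpolate linearly between the Poisson rates and the Gaussian variances. Each of the three expectations above then lies between its Gaussian versions with $v=1-Cb^2$ and $v=1+Cb^2$, up to $o(1)$. In these versions $bS_i$ is replaced by $\beta\sqrt v\,z_i$, and the added edges by $\beta\sqrt v\,z_3$.

Now apply~\eqref{eq:RPC}. Replacing the sum over $\tau$, or the hyperbolic cosine, by its largest term costs $O(1/\beta)$. By~\eqref{eq:control} and $\int\gamma\lesssim1$, replacing $v$ by $1$ costs $O(b^2)$.
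\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Differentiate along the curve $b=\beta/\sqrt{2c}$, with $\beta$ fixed, and put
\[
\mathsf D_n(u)=\frac{c^2}\beta\,\frac d{dc}\,\frac1n\E\log Z_n(u).
\]
Along a regular sequence, $\mathsf D_n$ converges to $\mathsf D=(c^2/\beta)(\psi(b)-\frac b2\psi'(b))$. By~\eqref{eq:fourier} and $c^2b^4=\beta^4/4$,
\begin{equation}\label{eq:D}
\mathsf D=\frac1{8\pi}\int Q(b\xi)\,M(d\xi),\qquad Q(x)=\frac{1-\cos x-\frac x2\sin x}{x^4}.
\end{equation}
The function $Q$ is bounded and continuous, with $Q(0)=1/24$. So $|\mathsf D|\lesssim1$, by Proposition~\ref{prop:smooth}.

For fixed $(c,b)$, the sequences $\mathsf D_n$ and $\mathsf V_n$ are bounded. Let $\mathcal L$ be the set of limit points $(\mathsf D,\mathsf V)$ of $(\mathsf D_n,\mathsf V_n)$ along regular sequences. For uniform $u$, the distance from $(\mathsf D_n,\mathsf V_n)$ to $\mathcal L$ tends to zero in probability. Otherwise~\eqref{eq:conc} and tightness would produce a regular sequence that stays away from $\mathcal L$. Write $\operatorname{Av}_N$ for the average over $u$ and over $n\le N$. By telescoping, \eqref{eq:crude} and the bound $\cE(c)\le\Ps\sqrt{2c}$,
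\begin{equation}\label{eq:avV}
\lim_{N\to\infty}\operatorname{Av}_N\mathsf V_n=f(c,b)/\beta\le\Ps+(\log2)/\beta .
\end{equation}
On the other hand, Lemma~\ref{lem:cavity} gives $\mathsf V\ge\Ps-o_\beta(1)$ on $\mathcal L$.

Consider any sequence of admissible pairs and points of $\mathcal L$ with $\beta\to\infty$ and $\mathsf V\to\Ps$. Such sequences exist, by~\eqref{eq:avV}. Along it $\cP(\gamma)\to\Ps$. By compactness and the uniqueness of the minimizer, $\gamma\to\gamma_*$ in $L^1$. Lemma~\ref{lem:cavity} then gives $\beta^{-1}\psi(\beta x)\to\Psi(x)-\Psi(0)$.

Changing one sign changes $A$ by at most $b$. The Efron--Stein inequality and~\eqref{eq:iid} therefore give $\E\Delta^2\le\beta^2$. Along a subsequence, $\chi(\xi/\beta)$ converges locally uniformly to a characteristic function $\chi_*\ge0$. By~\eqref{eq:fourier} and dominated convergence,
\[
\Psi(x)-\Psi(0)=\frac1\pi\int\chi_*(\xi)\,\frac{1-\cos\xi x}{\xi^2}\,d\xi .
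\]
The bound $M(\R)\lesssim1$ and Fatou's lemma give $\int\xi^2\chi_*<\infty$. So $\Psi$ is four times continuously differentiable, and
\[
\kappa=\frac1{96\pi}\int\xi^2\chi_*(\xi)\,d\xi .
\]
This is positive, because $\chi_*$ is nonnegative and continuous with $\chi_*(0)=1$. Rescale $\xi$ by $\beta$ in~\eqref{eq:D} and use the second assertion of Proposition~\ref{prop:smooth}. Since $w(0)=2$, we obtain $\mathsf D\to\kappa$. The limit does not depend on the subsequence.

Thus, for large $\beta$, a point of $\mathcal L$ has $\mathsf D$ close to $\kappa$ unless $\mathsf V$ exceeds $\Ps$ by a fixed amount. As $\mathsf D$ is bounded, for every $\epsilon>0$ there is $C_\epsilon$ such that, for large $\beta$,
\[
|\mathsf D-\kappa|\le\epsilon+C_\epsilon\big(\mathsf V-\Ps+o_\beta(1)\big)\qquad\text{on }\mathcal L .
\]
Averaging and using~\eqref{eq:avV}, we conclude that
\begin{equation}\label{eq:avD}
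\limsup_{N\to\infty}\big|\operatorname{Av}_N\mathsf D_n-\kappa\big|=o_\beta(1),
\end{equation}
uniformly over admissible pairs.

Finally, let $c$ be large and fix $\beta=c^{2/5}$. For every $c'\ge c$, the pair $(c',b')$ with $b'=\beta/\sqrt{2c'}$ is admissible. Integrate the definition of $\mathsf D_n$ from $c$ to $c'$, average, and let $N\to\infty$. By~\eqref{eq:avD} and bounded convergence,
\[
\frac{f(c',b')}\beta-\frac{f(c,b)}\beta=\big(\kappa+o_\beta(1)\big)\Big(\frac1c-\frac1{c'}\Big).
\]
By~\eqref{eq:entropy}, the left side differs from $\cE(c')/\sqrt{2c'}-\cE(c)/\sqrt{2c}$ by $O(\beta^{-3}\log^2\beta)=o(1/c)$. Letting $c'\to\infty$ gives
\[
\frac{\cE(c)}{\sqrt{2c}}=\Ps-\frac{\kappa+o(1)}c .
\]
Theorem~\ref{thm:ZB} turns this into the stated formula for $\MC(c)$.
\end{proof}

\section{Conclusions and further questions}

The expansion of $\MC(c)$ has no constant term, and its term of order $c^{-1/2}$ is determined by the SK model. We have not evaluated $\kappa$ numerically. Our proof also gives no rate for the remaining error, since it uses compactness.

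\begin{OpenProblem}
Find the order of the next term in Theorem~\ref{thm:main}.
\end{OpenProblem}

The Poisson structure of the graph is used throughout, and in particular in~\eqref{eq:iid}. We expect the fluctuations of the degrees to contribute to $\kappa$, so the constant should be different for regular graphs.

\begin{OpenProblem}
Find the third term for the maximum cut of random regular graphs, and for the minimum bisection in both models.
\end{OpenProblem}

\end{document}
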